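\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\term}[1]{{\textit{\textbf{#1}}}}

\title[Spaces all of whose duals are Grothendieck]{A Non-reflexive Banach Space All of Whose Duals Are Grothendieck}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Banach space $X$ is called a Grothendieck space if every $w^*$-null sequence in $X^*$ is weakly null. A Banach lattice is reflexive as soon as it and its dual are both Grothendieck, and Diestel asked in 1973 whether this holds for all Banach spaces. We prove that it does not: there is a separable non-reflexive Banach space all of whose duals are Grothendieck. We also determine the subspaces and the quotients of the spaces $X$ for which both $X$ and $X^*$ are Grothendieck. They are, respectively, the spaces with Grothendieck dual and the Grothendieck spaces. These results follow from a factorization theorem that applies to every bounded operator.
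\end{abstract}
\maketitle

\section{Introduction}
This paper starts from the last section of \cite{gao}. Recall that a Banach space $X$ is a \term{Grothendieck space} if every $w^*$-null sequence in $X^*$ is weakly null. Reflexive spaces are Grothendieck, and a separable Grothendieck space is reflexive. The basic non-reflexive examples are the order complete AM-spaces with unit, such as $\ell_\infty$; see \cite{gro}. We refer to \cite{gk} for a survey and to \cite{mn} for Banach lattices.

In \cite{gao}, Gao used unbounded order convergence in dual spaces to prove that an order continuous Banach lattice with the Grothendieck property, even just for positive sequences, is reflexive; see also \cite[Theorem~5.3.13]{mn}. The dual of a Grothendieck lattice is order continuous. Hence a Banach lattice $X$ is reflexive whenever $X$ and $X^*$ are both Grothendieck. Whether the lattice structure is needed here is a question that goes back to Diestel \cite{die}; it is recorded as open in \cite{bkl} and \cite[Section~3.2]{gk}.

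The known partial results involve Pe\l czy\'nski's \term{property (V)}, which says that every non-weakly compact operator on the space is an isomorphism on a copy of $c_0$. If $X$ and $X^*$ are Grothendieck and one of them has property (V), then $X$ is reflexive; cf.~\cite[Proposition~3.2.8]{gk}. This rules out the classical examples, including $H^\infty$ \cite{bou} and von Neumann algebras \cite{pf}, as well as the recent examples $\ell_\infty(E)$ with $E$ super-reflexive \cite{llwz}. Diestel also asked whether $X$ must be reflexive under the weaker assumption that $X$ and $X^*$ are weakly sequentially complete. Bourgain and Delbaen \cite{bd} showed that it need not be, but their space is separable and therefore not Grothendieck.

We consider the following problems:
\begin{enumerate}
\item decide whether $X$ is reflexive when $X$ and $X^*$, or even all the duals of $X$, are Grothendieck;
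\item describe the subspaces and the quotients of the spaces $X$ for which $X$ and $X^*$ are Grothendieck.
\end{enumerate}
Theorem~\ref{main} answers the first in the negative, and Theorem~\ref{char} solves the second. Both are deduced from Theorem~\ref{fact}.

The construction alternates two operations: writing a space as a quotient of some $\ell_1(\Gamma)$, and embedding a space into some $C(K)$. We then apply the interpolation formula of Davis, Figiel, Johnson and Pe\l czy\'nski \cite{dfjp}, but with a different pair of spaces at each scale. The resulting space is both a subspace of one $\ell_2$-sum and a quotient of another. This double description is modelled on the equivalence of the $K$- and $J$-methods of Lions and Peetre (see \cite[Section~3.3]{bl}), which Heinrich \cite{hei} applied to operator ideals. The quotient description gives the Grothendieck property of the even duals, and the subspace description gives that of the odd duals.

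All spaces are real and all operators are bounded. We write $B_X$ for the closed unit ball of $X$ and $X^{(n)}$ for its $n$-th dual, with $X^{(0)}=X$. A \term{metric surjection} is an operator that maps the open unit ball of its domain onto the open unit ball of its target. The second adjoint of a metric surjection is again one. We shall need three well-known facts, and include the proofs for convenience.

\begin{lemma}\label{basic}
\begin{enumerate}
\item\label{b1} If $S:E\to X$ is surjective and $(S^*x_n^*)$ is weakly null, then $(x_n^*)$ is weakly null. In particular, quotients of Grothendieck spaces are Grothendieck.
\item\label{b2} A bounded sequence in the dual of $(\bigoplus_k F_k)_{\ell_2}$ is weakly null iff its restriction to each $F_k$ is weakly null. In particular, $\ell_2$-sums of Grothendieck spaces are Grothendieck.
\item\label{b3} If $Y$ is a closed subspace of $X$, and $Y$ and $X/Y$ are Grothendieck, then so is $X$.
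\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{b1} holds because $S^*$ is an isomorphic embedding. \eqref{b2} holds because the bidual of the sum is $(\bigoplus_k F_k^{**})_{\ell_2}$, in which the finitely supported vectors are dense.

\eqref{b3} Suppose not. Then there are a $w^*$-null sequence $(x_n^*)$ in $X^*$ and $\xi\in X^{**}$ with $\xi(x_n^*)\geq1$ for all $n$. The restrictions $x_n^*|_Y$ are weakly null, so Mazur's theorem gives $y_n^*\in\operatorname{co}\{x_m^*:m\geq n\}$ with $\norm{y_n^*|_Y}\to0$. Choose $z_n^*\in Y^\perp=(X/Y)^*$ with $\norm{y_n^*-z_n^*}\to0$. The sequence $(z_n^*)$ is $w^*$-null, hence weakly null. This contradicts $\xi(y_n^*)\geq1$.
\end{proof}

\section{When is a quotient of an $\ell_2$-sum Grothendieck?}
The summands that occur in our construction are not Grothendieck, so Lemma~\ref{basic}\eqref{b2} does not apply to them directly. They only approximate Grothendieck spaces, and we need a quantitative form of Grothendieck's theorem to pass to the limit.

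The next lemma is known, with the optimal constant $1$ in place of $3$. It is due to Bendov\'a \cite{ben} for $\ell_\infty$ and to Lechner \cite{lec} in general. We give a short proof. Its main step is a quantitative form, for disjoint sequences, of the fact from \cite[Section~4]{gao} that in the dual of such a space a sequence which is both unbounded order null and $w^*$-null is norm null. Note that the bound on $(\mu_n)$ does not enter the conclusion.

\begin{lemma}\label{quant}
Let $V$ be an order complete AM-space with unit, $(\mu_n)$ a bounded sequence in $V^*$, and $\delta\geq0$. If $\limsup_n\abs{\mu_n(f)}\leq\delta$ for all $f\in B_V$, then $\limsup_n\abs{\xi(\mu_n)}\leq3\delta$ for all $\xi\in B_{V^{**}}$.
\end{lemma}
\begin{proof}
Write $V=C(K)$ with $K$ extremally disconnected. Fix $\xi\in B_{V^{**}}$, and pass to a subsequence along which $\abs{\xi(\mu_n)}$ tends to its upper limit. The measures $\mu_n$ lie in a common space $L_1(\lambda)$. By the subsequence splitting lemma and the Dunford--Pettis theorem (\cite[Section~5.2]{ak}), we may assume that $\mu_n=\nu_n+d_n$, where $(\nu_n)$ converges weakly to some $\nu$, the sequence $(d_n)$ is disjoint, and $\norm{d_n}\to d$. We claim that $d\leq\delta$.

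Let $I\subset\mathbb N$ be infinite and let $\eta>0$. Take $N>\sup_n\norm{d_n}/\eta$ and distinct indices $m_1,\dots,m_N\in I$. The measures $d_{m_i}$ are mutually singular, so there are pairwise disjoint clopen sets $O_1,\dots,O_N$ with $\abs{d_{m_i}}(K\setminus O_i)<\eta$. For each $n$, some $O_i$ satisfies $\abs{d_n}(O_i)<\eta$. Hence one and the same $O_i$ does so for infinitely many $n\in I$.

Given $\varepsilon>0$, apply this observation repeatedly with $\eta=2^{-j}\varepsilon$, $j\geq1$. We obtain indices $n_1<n_2<\cdots$ and clopen sets $U_j'$ such that
\[
\abs{d_{n_j}}(K\setminus U_j')<2^{-j}\varepsilon
\quad\text{and}\quad
\abs{d_{n_j}}(U_i')<2^{-i}\varepsilon\ \text{ for }i<j.
\]
The clopen sets $U_j=U_j'\setminus\bigcup_{i<j}U_i'$ are pairwise disjoint, and $\abs{d_{n_j}}(K\setminus U_j)<\varepsilon$. Pick $f_j\in B_V$ with $d_{n_j}(f_j)\geq\norm{d_{n_j}}-\varepsilon$. By order completeness, there is $f\in B_V$ that agrees with $(-1)^jf_j$ on $U_j$ for every $j$. Then
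\[
(-1)^jd_{n_j}(f)\geq\norm{d_{n_j}}-3\varepsilon .
\]
Since $(\nu_n(f))$ converges, it follows that
\[
2(d-3\varepsilon)\leq\limsup_n\mu_n(f)-\liminf_n\mu_n(f)\leq2\delta .
\]
As $\varepsilon$ is arbitrary, the claim follows.

For $g\in B_V$ we now have $\abs{\nu(g)}\leq\limsup_n\abs{\mu_n(g)}+d\leq2\delta$. Therefore $\lim_n\abs{\xi(\mu_n)}\leq\norm{\nu}+d\leq3\delta$.
\end{proof}

The following criterion will be used twice in the next section.

\begin{proposition}\label{crit}
Let $Z$ be a Banach space. Suppose that for each $k\geq1$ we are given
\begin{enumerate}
\item a Banach space $E_k$, an AM-space with unit $V_k$, and a metric surjection $q_k:E_k\to V_k$;
\item a contraction $u_k:E_k\to E_{k+1}$ and an operator $s_k:E_k\to Z$, with $s_{k+1}u_k=s_k$.
\end{enumerate}
Let $F_k$ be the space $E_k$ under the equivalent norm
\[
\max\big\{2^{-k}\norm{a},\,2^k\norm{q_ka}\big\},
\]
and assume that $S((a_k))=\sum_ks_ka_k$ defines a bounded surjection $S$ from $(\bigoplus_kF_k)_{\ell_2}$ onto $Z$. Then $Z^{(n)}$ is Grothendieck for every even $n\geq2$. If all the $V_k$ are order complete, then $Z$ is Grothendieck as well.
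\end{proposition}
\begin{proof}
Assume first that all the $V_k$ are order complete. Let $(z_n^*)$ be $w^*$-null in $Z^*$, scaled so that $\norm{S^*z_n^*}\leq1$. Fix $k$. The functional $s_k^*z_n^*$ has norm at most $1$ on $F_k$, and $a\mapsto(2^{-k}a,2^kq_ka)$ embeds $F_k$ isometrically into $E_k\oplus_\infty V_k$. By the Hahn--Banach theorem, we can write
\[
s_k^*z_n^*=\psi_n+q_k^*\mu_n,\qquad\norm{\psi_n}_{E_k^*}\leq2^{-k},\quad\norm{\mu_n}_{V_k^*}\leq2^k .
\]
Every $f\in V_k$ with $\norm f<1$ has the form $q_ka$ with $\norm a_{E_k}<1$, and then $\mu_n(f)=z_n^*(s_ka)-\psi_n(a)$. Hence $\limsup_n\abs{\mu_n(f)}\leq2^{-k}$ for such $f$, and by scaling for all $f\in B_{V_k}$. Lemma~\ref{quant}, applied to $q_k^{**}\xi$, yields
\begin{equation}\label{small}
\limsup_n\abs{\xi(s_k^*z_n^*)}\leq4\cdot2^{-k}\qquad\text{for all }\xi\in B_{E_k^{**}}.
\end{equation}

Now fix $j$ and $\xi\in B_{E_j^{**}}$. For $k>j$ we have $s_j=s_ku$, where $u=u_{k-1}\cdots u_j$ is a contraction. Applying \eqref{small} to $u^{**}\xi$ gives $\limsup_n\abs{\xi(s_j^*z_n^*)}\leq4\cdot2^{-k}$. Letting $k\to\infty$, we see that $(s_j^*z_n^*)_n$ is weakly null for every $j$. By Lemma~\ref{basic}\eqref{b2}, the sequence $(S^*z_n^*)$ is weakly null, and by Lemma~\ref{basic}\eqref{b1}, so is $(z_n^*)$. Thus $Z$ is Grothendieck.

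In the general case, observe that the hypotheses pass to biduals. Indeed, $q_k^{**}$ is a metric surjection, $u_k^{**}$ is a contraction, and $s_{k+1}^{**}u_k^{**}=s_k^{**}$. The second adjoint of the isometric embedding above is isometric, so the norm of $F_k^{**}$ is $\max\{2^{-k}\norm\xi,2^k\norm{q_k^{**}\xi}\}$. Also, $S^{**}$ maps $(\bigoplus_kF_k^{**})_{\ell_2}$ onto $Z^{**}$ and is given by $(\xi_k)\mapsto\sum_ks_k^{**}\xi_k$. Finally, $V_k^{**}$ is an order complete AM-space with unit. Hence the first part of the proof applies to $Z^{**}$ and, by induction, to all higher even duals.
\end{proof}

\section{Factorization of operators}
The theorem below imposes no condition on the operator or on the spaces. The cases $L=\{0\}$ and $W=\{0\}$ are allowed.

\begin{theorem}\label{fact}
Let $T:L\to W$ be an operator between Banach spaces. There exist a Banach space $X$, an isomorphic embedding $i:L\to X$ and a surjection $p:X\to W$ such that $T=pi$ and
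\begin{enumerate}
\item\label{f1} $(\ker p)^{(n)}$ is Grothendieck for every even $n\geq0$;
\item\label{f2} $(X/i(L))^{(n)}$ is Grothendieck for every odd $n$.
\end{enumerate}
If $L$ and $W$ are separable, one can instead choose $X$ separable, with \eqref{f1} holding for all even $n\geq2$ and \eqref{f2} unchanged.
\end{theorem}
\begin{proof}
We may assume that $\norm T\leq1$. The proof has four steps.

\medskip
\emph{Step 1: the spaces $L_k$ and $W_k$.} Put $L_0=L$, $W_0=W$ and $T_0=T$. Suppose that a contraction $T_k:L_k\to W_k$ has been defined. Choose a metric surjection $r_k:\ell_1(\Gamma_k)\to W_k$, and set
\[
L_{k+1}=L_k\oplus_1\ell_1(\Gamma_k),\qquad Q_k(a,b)=T_ka+r_kb .
\]
Then $Q_k:L_{k+1}\to W_k$ is a metric surjection that extends $T_k$. Next choose an isometric embedding $j_k:L_{k+1}\to C(K_k)$, with $K_k$ compact Hausdorff, and set
\[
W_{k+1}=W_k\oplus_\infty C(K_k),\qquad T_{k+1}a=(Q_ka,j_ka).
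\]
Then $T_{k+1}:L_{k+1}\to W_{k+1}$ is an isometric embedding. For the general statement, we take each $C(K_k)$ to be a space $\ell_\infty(\Delta_k)$, so that it is order complete. For the separable statement, we take $\Gamma_k=\mathbb N$ and $K_k=[0,1]$, so that all $L_k$ and $W_k$ are separable.

Consider the vector space $M=W\times\prod_{k\geq0}C(K_k)$ and the coordinate projections $P_k:M\to W_k$. The seminorms $\abs w_k=\norm{P_kw}$ increase with $k$ and separate the points of $M$. For $a\in L_m$ and $k\geq m$ we have $T_{k+1}a=(T_ka,j_ka)$. Hence there is a unique $w\in M$ with $P_kw=T_ka$ for all $k\geq m$. The map $a\mapsto w$ is linear and injective on $\bigcup_mL_m$, and we identify $a$ with $w$. Thus $L=L_0\subset L_1\subset\cdots\subset M$. We continue to write $\norm a$ for the norm of $a$ in any $L_m$ that contains it. By construction:
\begin{enumerate}
\item[(a)] $\abs a_k\leq\norm a$ for all $a\in\bigcup_mL_m$ and all $k\geq0$, with equality when $k\geq1$ and $a\in L_k$;
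\item[(b)] for each $k\geq0$, the restriction of $P_k$ to $L_{k+1}$ is the metric surjection $Q_k:L_{k+1}\to W_k$.
\end{enumerate}

\medskip
\emph{Step 2: the space $X$.} For $k\geq1$ and $w\in M$, put
\[
\kappa_k(w)=\inf\big\{2^{-k}\norm a+2^k\abs{w-a}_k:\ a\in L_k\big\}.
\]
This seminorm depends only on $P_kw$, and (a) gives
\begin{equation}\label{equiv}
2^{-k}\abs w_k\leq\kappa_k(w)\leq2^k\abs w_k .
\end{equation}
So $\kappa_k$ induces an equivalent norm on $W_k$. Denote $W_k$ with this norm by $H_k$. Define
\[
X=\Big\{w\in M:\ \norm w_X=\Big(\sum_{k\geq1}\kappa_k(w)^2\Big)^{1/2}<\infty\Big\}.
\]
The map $w\mapsto(P_kw)_{k\geq1}$ identifies $X$ with the closed subspace of $(\bigoplus_kH_k)_{\ell_2}$ formed by the sequences that are compatible with the projections $W_{k+1}\to W_k$. Hence $X$ is a Banach space, and it is separable if all the $W_k$ are.

For $k\geq0$ and $a\in L_{k+1}$, put $\rho_k(a)=\max\{2^{-k}\norm a,2^k\abs a_k\}$. If $1\leq m\leq k$, then $\kappa_m(a)\leq2^m\abs a_m\leq2^m\abs a_k$. If $m>k$, then $a\in L_m$, so $\kappa_m(a)\leq2^{-m}\norm a$. In both cases,
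\begin{equation}\label{JK}
\kappa_m(a)\leq2^{-\abs{m-k}}\rho_k(a)\qquad(a\in L_{k+1},\ m\geq1).
\end{equation}
In particular, each $L_k$ is contained in $X$, and the inclusion is bounded.

Let $i:L\to X$ be the inclusion and let $p=P_0|_X$. For $a\in L$, (a) and \eqref{equiv} give $\norm a=\abs a_1\leq2\norm a_X$, so $i$ is an isomorphic embedding. The map $p$ is bounded because $\abs w_0\leq\abs w_1\leq2\norm w_X$. It is surjective because $P_0(L_1)=W$ by (b). Clearly $pi=T$.

\medskip
\emph{Step 3: proof of \eqref{f1}.} We apply Proposition~\ref{crit} to $Z=\ker p$. For $k\geq1$, let
\[
E_k=L_{k+1}\cap\ker P_0,\qquad V_k=C(K_0)\oplus_\infty\cdots\oplus_\infty C(K_{k-1})\subset W_k,
\]
where $E_k$ carries the norm of $L_{k+1}$, and let $q_k=P_k|_{E_k}$. If $a\in L_{k+1}$, then $P_ka\in V_k$ iff $P_0a=0$. So (b) shows that $q_k:E_k\to V_k$ is a metric surjection. Let $u_k:E_k\to E_{k+1}$ and $s_k:E_k\to Z$ be the inclusions. The norm of $F_k$ is then $\rho_k$. By \eqref{JK} and Young's inequality for convolutions,
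\[
\Big\lVert\sum_ka_k\Big\rVert_X\leq3\Big(\sum_k\rho_k(a_k)^2\Big)^{1/2}
\]
for every finitely supported sequence with $a_k\in E_k$. Hence $S$ is well defined and bounded.

To see that $S$ is onto, fix $w\in Z$ and put $t_k=\kappa_k(w)+2^{-k}$, so that $(t_k)\in\ell_2$. For $k\geq1$, choose $b_k\in L_k$ with
\[
\norm{b_k}<2^kt_k\quad\text{and}\quad\abs{w-b_k}_k<2^{-k}t_k .
\]
Since $P_0w=0$, we have $\abs{b_k}_0<2^{-k}t_k$. By (b), there is $c_k\in L_1$ with $P_0c_k=P_0b_k$ and $\norm{c_k}<2^{-k}t_k$. Then $e_k=b_k-c_k$ belongs to $L_k\cap\ker P_0$ and satisfies
\[
\norm{e_k}\leq2^{k+1}t_k,\qquad\abs{w-e_k}_k\leq2^{1-k}t_k .
\]
Put $a_1=e_2$ and $a_k=e_{k+1}-e_k$ for $k\geq2$. Then $a_k\in E_k$, and for $k\geq2$,
\begin{align*}
2^{-k}\norm{a_k}&\leq4t_{k+1}+2t_k,\\
2^k\abs{a_k}_k&\leq2^k\big(\abs{w-e_{k+1}}_{k+1}+\abs{w-e_k}_k\big)\leq t_{k+1}+2t_k .
\end{align*}
Thus $(a_k)\in(\bigoplus_kF_k)_{\ell_2}$. The partial sums $a_1+\dots+a_k=e_{k+1}$ converge to $w$ in each seminorm $\abs\cdot_m$. These seminorms are continuous on $X$ and separate its points, so $S((a_k))=w$.

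Proposition~\ref{crit} now gives \eqref{f1} for all even $n\geq2$. In the general construction the $V_k$ are order complete, so it also gives the case $n=0$.

\medskip
\emph{Step 4: proof of \eqref{f2}.} For $k\geq1$, the subspace $P_kL$ is closed in $H_k$ by (a). Consider the contraction
\[
R:X/L\to\Big(\bigoplus_{k\geq1}H_k/P_kL\Big)_{\ell_2},\qquad R(w+L)=(P_kw+P_kL)_k .
\]
We claim that $R$ is bounded below. Fix $w\in X$, and let $(t_k)\in\ell_2$ be any sequence with $t_k>\inf_{b\in L}\kappa_k(w-b)$ for all $k$. Choose $b_k\in L$ with $\kappa_k(w-b_k)<t_k$. By (a) and \eqref{equiv},
\[
\norm{b_k-b_1}=\abs{b_k-b_1}_1\leq\abs{w-b_k}_k+\abs{w-b_1}_1\leq2^kt_k+2t_1 .
\]
Since $b_k-b_1\in L_k$, it follows that
\[
\kappa_k(w-b_1)\leq t_k+2^{-k}\norm{b_k-b_1}\leq2t_k+2^{1-k}t_1 .
\]
Hence $\norm{w-b_1}_X\leq4\norm{(t_k)}_2$, and so $\norm{w+L}\leq4\norm{R(w+L)}$. This proves the claim. Consequently, $R^*$ is surjective.

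We now apply Proposition~\ref{crit} to $Z=(X/L)^*$, with new data. For $k\geq1$, let
\[
E_k=\{\mu\in W_k^*:\mu|_{P_kL}=0\},\qquad V_k=\{\varphi\in L_k^*:\varphi|_L=0\},
\]
with the norms of $W_k^*$ and $L_k^*$, and let $q_k=T_k^*|_{E_k}$. Since $L_k=L\oplus_1\ell_1(\Gamma_0\sqcup\dots\sqcup\Gamma_{k-1})$, the space $V_k$ is isometric to $\ell_\infty(\Gamma_0\sqcup\dots\sqcup\Gamma_{k-1})$, an order complete AM-space with unit. Since $T_k$ is an isometric embedding, every $\varphi\in V_k$ equals $T_k^*\mu$ for some $\mu\in W_k^*$ of the same norm, and this $\mu$ lies in $E_k$. So $q_k$ is a metric surjection. Let $u_k$ be composition with the projection $W_{k+1}\to W_k$, and put $(s_k\mu)(w+L)=\mu(P_kw)$. Then $u_k:E_k\to E_{k+1}$ is a contraction and $s_{k+1}u_k=s_k$.

By the definition of $\kappa_k$, the norm of a functional $\mu$ on $H_k$ is
\[
\max\big\{2^{-k}\norm\mu_{W_k^*},\,2^k\norm{T_k^*\mu}\big\}.
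\]
Hence $F_k=(H_k/P_kL)^*$ isometrically, and $S=R^*$ is a bounded surjection onto $Z$. By Proposition~\ref{crit}, the space $(X/L)^*$ and all its even duals are Grothendieck. This is \eqref{f2}.
\end{proof}

Thus, as far as the Grothendieck property is concerned, the even duals of $X$ are governed by $W$ alone and the odd duals by $L$ alone.

\begin{corollary}\label{parity}
Let $L$, $W$ and $X$ be as in Theorem~\ref{fact}, and let $n\geq0$. In the separable version, assume that $n\geq1$.
\begin{enumerate}
\item If $n$ is even, then $X^{(n)}$ is Grothendieck iff $W^{(n)}$ is.
\item If $n$ is odd, then $X^{(n)}$ is Grothendieck iff $L^{(n)}$ is.
\end{enumerate}
\end{corollary}
\begin{proof}
For even $n$, the $n$-th adjoint of $p$ maps $X^{(n)}$ onto $W^{(n)}$, with kernel isomorphic to $(\ker p)^{(n)}$. For odd $n$, the $n$-th adjoint of $i$ maps $X^{(n)}$ onto $L^{(n)}$, with kernel isomorphic to $(X/i(L))^{(n)}$. In both cases the kernel is Grothendieck by Theorem~\ref{fact}. Now apply Lemma~\ref{basic}\eqref{b1} and \eqref{b3}.
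\end{proof}

\section{When are a space and its dual both Grothendieck?}
We can now answer Diestel's question. The restriction $n\geq1$ below is necessary, because separable Grothendieck spaces are reflexive.

\begin{theorem}\label{main}
There is a separable non-reflexive Banach space $E$ such that $E^{(n)}$ is Grothendieck for every $n\geq1$. In particular, $X=E^*$ is a non-reflexive Banach space such that $X$, $X^*$, $X^{**},\dots$ are all Grothendieck.
\end{theorem}
\begin{proof}
Apply the separable version of Theorem~\ref{fact} to the zero operator from $L=\ell_1$ to $W=\{0\}$, and call the resulting space $E$. It contains a copy of $\ell_1$, so it is not reflexive. The odd duals of $\ell_1$ are order complete AM-spaces with unit, and hence are Grothendieck by Lemma~\ref{quant} with $\delta=0$. The even duals of $W$ are trivially Grothendieck. The conclusion follows from Corollary~\ref{parity}.
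\end{proof}

Being the dual of a separable space, $X$ is isometric to a $w^*$-closed subspace of $\ell_\infty$. Its complexification gives an example over the complex scalars. One can also arrange that the space and its dual are isomorphic.

\begin{corollary}
There is a non-reflexive Grothendieck space that is isomorphic to its dual.
\end{corollary}
\begin{proof}
Let $E$ be as in Theorem~\ref{main}, and let $Y_n$ be the $\ell_2$-sum of countably many copies of $E^{(n)}$. The space $Z=(\bigoplus_{n\geq1}Y_n)_{\ell_2}$ is not reflexive, and it is Grothendieck by Lemma~\ref{basic}\eqref{b2}. Moreover, $Z^*=(\bigoplus_{n\geq2}Y_n)_{\ell_2}$, so $Z\simeq Y_1\oplus Z^*$. Since $E^*$ is complemented in $E^{***}$, we have $Y_3\simeq Y_1\oplus Y$ for some space $Y$. As $Y_1\simeq Y_1\oplus Y_1$, this gives $Y_3\simeq Y_1\oplus Y_3$. Therefore $Z^*\simeq Y_1\oplus Z^*\simeq Z$.
\end{proof}

We turn to the second problem of the introduction. Let $\mathcal G$ be the class of Banach spaces $X$ such that both $X$ and $X^*$ are Grothendieck. The obvious restrictions on its subspaces and quotients are the only ones.

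\begin{theorem}\label{char}
Let $L$ and $W$ be Banach spaces.
\begin{enumerate}
\item\label{c1} $L$ is isomorphic to a subspace of a member of $\mathcal G$ iff $L^*$ is Grothendieck.
\item\label{c2} $W$ is isomorphic to a quotient of a member of $\mathcal G$ iff $W$ is Grothendieck.
\item\label{c3} If $L^*$ and $W$ are Grothendieck, then every operator from $L$ to $W$ is an isomorphic embedding into a member of $\mathcal G$ followed by a surjection.
\end{enumerate}
\end{theorem}
\begin{proof}
Statement \eqref{c3} follows from Theorem~\ref{fact} and Corollary~\ref{parity} with $n=0$ and $n=1$. Applying it with $W=\{0\}$ gives the ``if'' part of \eqref{c1}, and applying it with $L=\{0\}$ gives the ``if'' part of \eqref{c2}. The converses follow from Lemma~\ref{basic}\eqref{b1}, since the dual of a subspace of $X$ is a quotient of $X^*$.
\end{proof}

For example, every AL-space embeds into a member of $\mathcal G$, and every order complete AM-space with unit is a quotient of one. In these two cases, Corollary~\ref{parity} shows that all higher duals of that member can be taken to be Grothendieck too.

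\begin{remark}
Let $E$ be as in Theorem~\ref{main}. The dual of a Grothendieck space is weakly sequentially complete, and $E^{(n)}$ embeds into $E^{(n+2)}$. Hence $E$ and all its duals are weakly sequentially complete, and none of them contains $c_0$. Being non-reflexive, they all fail property (V); compare \cite[Problems~4 and~5]{gk}. A Grothendieck space that is isomorphic to a complemented subspace of a Banach lattice has property (V) by \cite[Proposition~3.2.7]{gk}. So no dual of $E$ is isomorphic to a complemented subspace of a Banach lattice.

On the other hand, every $L_k$ in the construction of $E$ is an AL-space, and every $W_k$ is an AM-space. The lattice structure is lost in the maps $T_k$ and $Q_k$ between them, and the reflexivity theorem of \cite{gao} shows that this loss cannot be avoided.
\end{remark}

\end{document}
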